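\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\def\w{\wedge}
\def\dbar{\bar\partial}
\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\J{{\mathcal J}}
\def\1{{\bf 1}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\title[Pluriharmonic currents and a generalized Siu theorem]
{Pluriharmonic currents, a generalized Siu theorem, and King's formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $T$ be a positive $dd^c$-closed current, of any bidimension, on a compact
K\"ahler manifold. We show that $T$ is dominated by a closed positive current of
comparable mass. We then prove that the upper level sets of the Lelong numbers of
$T$ are analytic and that $T$ has a Siu decomposition. This leads to a King formula
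for the products of $T$ with Bochner-Martinelli currents. The main tool is a
B\'ezout inequality for two $dd^c$-closed forms. An example shows that the results
have no local counterpart.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact K\"ahler manifold of dimension $n$ and let $T$ be a positive
current of bidimension $(p,p)$ on $X$. If $T$ is closed, then its singularities are
governed by analytic sets. Writing $\ell_x(T)$ for the Lelong number at $x$, Siu's
theorem, \cite{Siu}, asserts that
\[
E_c(T)=\{x\in X;\ \ell_x(T)\ge c\},\qquad c>0,
\]
is analytic. It follows that $T$ is the sum of a series of subvarieties and a
current with smaller level sets, which contains King's characterization, \cite{King},
of analytic cycles. In \cite{ASWY}, Andersson, Samuelsson Kalm, Wulcan and Yger
determine this decomposition for the Bochner-Martinelli currents of an ideal sheaf,
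and identify their Lelong numbers with the Segre numbers of nonproper intersection
theory. Dinh and Sibony, \cite{DSdens}, have developed a theory of nonproper
intersections for arbitrary closed positive currents.

Many natural positive currents are not closed but only \emph{pluriharmonic}, i.e.,
$dd^cT=0$. For instance, a generic holomorphic foliation of $\P^2$ directs no closed
positive current, whereas it does direct a pluriharmonic one, see \cite{BS,FS}. Let
us recall what is known for this larger class. Lelong numbers exist by Skoda,
\cite{Sk}, and they are independent of coordinates by Alessandrini and Bassanelli,
\cite{AB}. The question whether Siu's theorem holds was taken up by Dinh and
Lawrence, \cite{DL}, who treated rectifiable currents, and by Vigny, \cite{V}, who
reduced it to bidegree $(1,1)$. Recently Dinh and Nguy\^en, \cite{DN}, answered it
for currents of bidimension $(1,1)$ on projective manifolds and on compact K\"ahler
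surfaces. Intersections of two pluriharmonic currents on a surface were studied in
\cite{FS,DNS}. In higher dimension Nguy\^en, \cite{N}, treats the case where all
factors but one are closed.

In this paper we answer the question in all dimensions and bidimensions. The reason
behind the answer is the following structure theorem. Here
$\|T\|=\int T\w\omega^p$ is the mass with respect to a K\"ahler form $\omega$.

\begin{thm}[Domination theorem]\label{dom}
Let $(X,\omega)$ be a compact K\"ahler manifold. There is a constant $C$ such that
for each positive pluriharmonic current $T$ on $X$ there is a closed positive
current $S$, of the same bidimension, with
\[
T\le S,\qquad \|S\|\le C\|T\|.
\]
If $T$ is strongly positive, then $S-T$ can be taken strongly positive.
\end{thm}

\begin{thm}[Generalized Siu theorem]\label{siu}
Let $T$ be a positive pluriharmonic current of bidimension $(p,p)$ on a compact
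K\"ahler manifold $X$. For each $c>0$ the set $E_c(T)$ is analytic, of dimension at
most $p$. Moreover,
\begin{equation}\label{dec}
T=\sum_j\beta_j[Z_j]+N,
\end{equation}
where the $Z_j$ are at most countably many irreducible subvarieties of dimension $p$,
the $\beta_j$ are positive constants, and $N$ is a positive pluriharmonic current
such that $\dim E_c(N)<p$ for all $c>0$.
\end{thm}

Both theorems apply to currents on a singular projective variety, by pushing them
forward to $\P^m$. We get a version of King's theorem and an algebraization
criterion.

\begin{cor}\label{alg}
Let $T$ be as in Theorem~\ref{siu}.

\noindent (i) If $\ell_x(T)>0$ almost everywhere with respect to $T\w\omega^p$, then
$T=\sum\beta_j[Z_j]$. In particular $T$ is closed.

\noindent (ii) If $T$ has mass on a connected $p$-dimensional complex submanifold $V$
of some open subset of $X$, then $V$ lies in a compact analytic subset of $X$ of
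dimension $p$.
\end{cor}

Thus a $p$-dimensional leaf of a holomorphic foliation that carries mass of $T$ is
contained in a compact subvariety of dimension $p$. In Section~\ref{kingsec} we
extend the King formula of \cite{ASWY} from cycles to pluriharmonic currents. We also
obtain there the mass bound needed to intersect any number of such currents.

Siu's theorem for closed currents is local. For pluriharmonic currents the local
statement fails for a trivial reason: take $h[V]$, where $h$ is a nonconstant
positive harmonic function on a curve $V$. One might still expect the level sets to
be \emph{contained} in analytic sets of the right dimension, but this is false too.

\begin{thm}\label{local}
There is a positive pluriharmonic current $T$ of bidimension $(1,1)$ in a bidisc such
that $E_{1/4}(T)$ is not contained in any countable union of local analytic curves.
In particular, $T$ is not dominated by a closed positive current.
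\end{thm}

The proof of Theorem~\ref{dom} rests on a B\'ezout inequality, proved in
Section~\ref{bezsec} with the help of Yau's theorem. The way the Monge-Amp\`ere
equation is used there is due to Chiose, \cite{Ch}, and was refined by Xiao,
\cite{X}, and Popovici, \cite{P}. They combine it with a duality argument of Lamari,
\cite{L}, to compare closed classes. Our observation is that neither factor in the
inequality has to be closed, so that duality produces a closed majorant of a form
that is not closed. For surfaces such an inequality also follows from the energy
estimates in \cite{FS}. In Section~\ref{domsec} we pass from forms to currents by a
one-sided variant of the regularization in \cite{DSreg}. Domination only shows that
$E_c(T)$ is contained in an analytic set. To get analyticity we prove in
Section~\ref{gensec} that $\ell_x(T)$ is constant almost everywhere along every
irreducible subvariety. Theorem~\ref{siu} is proved in Section~\ref{siusec} and
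Theorem~\ref{local} in Section~\ref{exsec}.

\section{Preliminaries}

We assume that $X$ is connected, and we normalize so that
$dd^c=(i/2\pi)\partial\dbar$. Measures are closed and pluriharmonic functions on $X$
are constant, so in the proofs of Theorems~\ref{dom} and~\ref{siu} we may assume
that $0<p<n$.

\subsection{Positive currents}
We refer to \cite[Chapter~III]{Dem} for the basic facts. Positive means weakly
positive unless we say otherwise. The coefficients of a positive form or current are
bounded by a dimensional constant times its trace. The strongly positive currents are
those that are nonnegative on all positive test forms.

Let $T$ be positive and pluriharmonic. If $\Theta$ is a closed strongly positive
form, then $T\w\Theta$ is positive and pluriharmonic. The integral of $T$ against a
closed form does not change if we add a $dd^c$-exact form. Thus $T$ has a cohomology
class, and
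\begin{equation}\label{coh}
\int T\w(\omega+dd^c\varphi)^p=\|T\|
\end{equation}
for all smooth $\varphi$. The next lemma will replace integration by parts.

\begin{lma}\label{sqrt}
Let $R$ be a positive pluriharmonic current of bidimension $(q,q)$, $q\ge1$, on a
compact K\"ahler manifold $(M,\omega)$. Let $u$ be smooth with $-\lambda\le u\le0$
and $dd^cu\ge-A\omega$, where $\lambda\ge1$. If $\phi$ is a smooth $(q-1,q-1)$-form,
then
\[
\Big|\int u\,R\w dd^c\phi\Big|\le C\sqrt\lambda\,\|R\|,
\]
where $C$ only depends on $M$, $\omega$, $A$ and $\phi$.
\end{lma}

\begin{proof}
The current $R\w(A\omega+dd^cu)$ is positive and has mass $A\|R\|$. Testing
$dd^cR=0$ on $u^2\omega^{q-1}$ we get
\begin{equation}\label{energy}
\frac{i}{2\pi}\int R\w\partial u\w\dbar u\w\omega^{q-1}
=-\int u\,R\w dd^cu\w\omega^{q-1}\le\lambda A\|R\|.
\end{equation}
Testing it on $u\phi$ we get
\[
\int u\,R\w dd^c\phi=-\int R\w dd^cu\w\phi
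-\frac{i}{2\pi}\int R\w(\partial u\w\dbar\phi-\dbar u\w\partial\phi).
\]
The first term on the right is $O(\|R\|)$. By a partition of unity, $\dbar\phi$ is a
finite sum of forms $\bar\eta\w\Phi$, where $\eta$ is a $(1,0)$-form and $\Phi$ is
strongly positive, and similarly for $\partial\phi$. The Cauchy-Schwarz inequality for
$R\w\Phi$ and \eqref{energy} show that the second term is $O(\sqrt\lambda\,\|R\|)$.
\end{proof}

\subsection{Lelong numbers}
Let $z$ be local coordinates centered at $x$, let $B_r=\{|z|<r\}$, and put
\[
\ell(r)=r^{-2p}\int_{B_r}T\w(dd^c|z|^2)^p.
\]
If $T$ is positive and pluriharmonic, then $\ell(r)$ decreases to $\ell_x(T)$ when
$r$ decreases to $0$. The limit is upper semicontinuous in $x$ and does not depend on
the coordinates, \cite{Sk,AB}. Clearly it is additive in $T$. If $T$ has no mass on
$\partial B_r$ and $\epsilon>0$, then
\begin{equation}\label{jensen}
\int_{B_r}T\w\big(dd^c\log(|z|^2+\epsilon)\big)^p
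=\Big(\frac{r^2}{r^2+\epsilon}\Big)^p\ell(r).
\end{equation}
In fact, the difference of the two sides is $\int_{B_r}T\w dd^cv\w\Xi$, where $\Xi$
is smooth and closed and
\[
v=\log\frac{|z|^2+\epsilon}{r^2+\epsilon}-\frac{|z|^2-r^2}{r^2+\epsilon}.
\]
Since $v$ vanishes to second order on $\partial B_r$, its extension by zero is
$C^{1,1}$. After mollifying it, we see from $dd^cT=0$ that the integral vanishes.

For a closed positive current $S$ of bidimension $(p,p)$ we will use the following
facts, \cite{Siu,Dem}. The sets $E_c(S)$ are analytic, of dimension at most $p$, and
$S$ has no mass on analytic sets of dimension less than $p$. If $Z$ is irreducible of
dimension $p$, then $\1_ZS=\beta[Z]$, where $\beta$ is the generic Lelong number of
$S$ along $Z$.

\subsection{Bochner-Martinelli forms of an ideal sheaf}\label{bm}
Let $\J$ be a coherent ideal sheaf with zero set $Z$ on a compact K\"ahler manifold
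$(M,\omega)$. Choose a finite open cover $U_i$, tuples $f_i$ that generate $\J$ on
$U_i$, and real $\chi_i\in C_c^\infty(U_i)$ without common zeros. Put
\[
\rho=\sum_i\chi_i^2|f_i|^2,\qquad u_\epsilon=\log(\rho+\epsilon).
\]
After scaling we have $\rho\le1/2$, so that
\begin{equation}\label{range}
-\lambda\le u_\epsilon\le0\quad\text{if}\quad\epsilon=e^{-\lambda},\ \lambda\ge1.
\end{equation}
By \cite[Lemma~2.1]{DP}, $dd^c\log\rho\ge-C\omega$. Since $|f_i|^2\le C\rho$ on the
support of $\chi_i$, the Cauchy-Schwarz inequality gives
$dd^c\rho\ge\frac12\sum\chi_i^2dd^c|f_i|^2-C\rho\,\omega$. Furthermore,
\[
dd^cu_\epsilon=\frac{\epsilon\,dd^c\rho}{(\rho+\epsilon)^2}
+\frac{\rho^2}{(\rho+\epsilon)^2}\,dd^c\log\rho .
\]
Hence there is an $A>0$, independent of $\epsilon$, such that
\begin{equation}\label{W}
W_\epsilon:=A\omega+dd^cu_\epsilon\ \ge\
\frac{\epsilon}{2(\rho+\epsilon)^2}\sum_i\chi_i^2\,dd^c|f_i|^2\ \ge\ 0.
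\end{equation}
The powers of $W_\epsilon$ are global versions of the forms used in \cite{ASWY} to
regularize Bochner-Martinelli currents.

In Sections~\ref{domsec} and~\ref{gensec} we take $M=X\times X$, with the product
K\"ahler form, and let $\J$ be the ideal of the diagonal. We then choose the $U_i$
that meet the diagonal to be products of a coordinate chart with itself, with
$f_i(x,y)=x-y$ in these coordinates.

\section{A B\'ezout inequality}\label{bezsec}

If two closed positive forms have complementary bidegrees, then the integral of their
product is a cup product, so it is bounded by the product of their masses. For
pluriharmonic forms the integral is not determined by the cohomology classes, but the
bound remains true.

\begin{prop}\label{bez}
Let $T$ and $\Phi$ be smooth positive pluriharmonic forms on $X$ of bidegrees
$(n-p,n-p)$ and $(p,p)$, and let $V=\int\omega^n$. Then
\[
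\int_X|T\w\Phi|\le\frac{c_n}{V}\,\|T\|\,\|\Phi\|,
\]
where $c_n$ only depends on $n$.
\end{prop}

\begin{proof}
Since the trace of a positive form bounds its coefficients, we have pointwise
\begin{equation}\label{point}
\frac{|T\w\Phi|}{\alpha^n}\le c_n\,\frac{T\w\alpha^p}{\alpha^n}\cdot
\frac{\Phi\w\alpha^{n-p}}{\alpha^n}
\end{equation}
for every Hermitian metric $\alpha$. Write $T\w\Phi=F\omega^n$. For $\delta>0$ let
$F_\delta=(F^2+\delta^2)^{1/2}$ and $m_\delta=\int F_\delta\,\omega^n$. By Yau's
theorem, \cite{Y}, there is a K\"ahler form $\alpha=\omega+dd^c\varphi$ such that
\[
\alpha^n=\frac{V}{m_\delta}\,F_\delta\,\omega^n.
\]
Take square roots in \eqref{point} and integrate against $\alpha^n$. The left hand
side becomes
\[
\Big(\frac{V}{m_\delta}\Big)^{1/2}\int(|F|F_\delta)^{1/2}\omega^n
\ge\Big(\frac{V}{m_\delta}\Big)^{1/2}\int|F|\,\omega^n.
\]
By the Cauchy-Schwarz inequality and \eqref{coh}, the right hand side is at most
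\[
\Big(c_n\int T\w\alpha^p\int\Phi\w\alpha^{n-p}\Big)^{1/2}
=\big(c_n\|T\|\,\|\Phi\|\big)^{1/2}.
\]
Let $\delta\to0$. Then $m_\delta\to\int|F|\omega^n$, and the proposition follows.
\end{proof}

\section{Proof of the domination theorem (Theorem~\ref{dom})}\label{domsec}

We begin with smooth forms.

\begin{prop}\label{smooth}
Let $T$ be a smooth positive pluriharmonic form of bidimension $(p,p)$. There is a
closed current $S$ such that $S-T$ is strongly positive and $\|S\|=c_n\|T\|$.
\end{prop}

\begin{proof}
Let $\mathcal E$ be the space of real smooth $(p,p)$-forms on $X$, and let
$\mathcal N$ be the subspace of pluriharmonic ones. Put $K=c_n\|T\|/V$ and
\[
\Lambda(\Phi)=\int(K\omega^{n-p}-T)\w\Phi,\qquad\Phi\in\mathcal N.
\]
By Proposition~\ref{bez}, $\Lambda(\Phi)\ge0$ if $\Phi\in\mathcal N$ is positive.
Every element of $\mathcal E$ is dominated by a multiple of $\omega^p\in\mathcal N$.
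By the extension theorem of M.~Riesz, $\Lambda$ therefore extends to a linear
functional on $\mathcal E$ that is nonnegative on all positive forms. This extension
is a strongly positive current $R$.

Let $S=T+R$. Then $S$ and $K\omega^{n-p}$ agree on $\mathcal N$. If $\gamma$ is a
smooth $(p-1,p)$-form, then $\partial\gamma+\dbar\bar\gamma$ belongs to $\mathcal N$,
and $\omega^{n-p}$ vanishes on it by Stokes' theorem. Hence so does $S$, which means
that $dS=0$. Testing on $\omega^p$ we find that $\|S\|=KV=c_n\|T\|$.
\end{proof}

In general one cannot approximate a positive pluriharmonic current by smooth forms of
the same kind while staying in its cohomology class. For our purpose it is enough to
approximate a majorant.

\begin{lma}\label{reg}
There are $c,C>0$, depending only on $(X,\omega)$, with the following property. If
$T$ is positive and pluriharmonic, then there are smooth positive pluriharmonic forms
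$T_\epsilon$ such that $\|T_\epsilon\|\le C\|T\|$ and every weak limit $T'$ of
$T_\epsilon$, as $\epsilon\to0$, satisfies $T'\ge cT$. If $T$ is strongly positive,
then so is $T'-cT$.
\end{lma}

\begin{proof}
Let $W_\epsilon$ be the forms \eqref{W} for the diagonal in $X\times X$, let
$\pi_1,\pi_2$ be the projections, and put
\[
T_\epsilon=(\pi_2)_*\big(\pi_1^*T\w W_\epsilon^n\big).
\]
Since $W_\epsilon^n$ is smooth, closed and strongly positive, $T_\epsilon$ is smooth,
pluriharmonic and positive. The difference between $W_\epsilon^n$ and
$A^n(\pi_1^*\omega+\pi_2^*\omega)^n$ is $dd^c$-exact. Hence $\|T_\epsilon\|$ is a
fixed multiple of $\|T\|$.

We can cover $X$ by finitely many relatively compact open subsets $X_i$ of the
coordinate charts, such that $\chi_i^2$ is bounded from below near the diagonal over
$X_i$. There we also have $\rho\le C|x-y|^2$. For small $\epsilon$, \eqref{W} thus
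gives
\[
W_\epsilon\ge c'\epsilon^{-1}dd^c|x-y|^2
\quad\text{if}\quad y\in X_i,\ |x-y|^2<\epsilon.
\]
Fix a smooth function $0\le\kappa\le1$ with compact support in the unit ball of
$\C^n$, not identically zero. It follows that over $X_i$,
\[
W_\epsilon^n\ge(c')^n\epsilon^{-n}\kappa\big((x-y)/\sqrt\epsilon\,\big)\,
(dd^c|x-y|^2)^n
\]
in the strong sense. The right hand side is the kernel of a fixed multiple of
convolution with an approximate identity $\kappa_\epsilon$. Therefore
$T_\epsilon\ge c\,T*\kappa_\epsilon$ on $X_i$, and this holds in the strong sense if
$T$ is strongly positive. Since $T*\kappa_\epsilon\to T$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{dom}]
Apply Proposition~\ref{smooth} to the forms $T_\epsilon$ in Lemma~\ref{reg}. We get
closed currents $S_\epsilon$ such that $S_\epsilon-T_\epsilon$ is strongly positive
and $\|S_\epsilon\|\le c_nC\|T\|$. Along a subsequence, $S_\epsilon\to S'$ and
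$T_\epsilon\to T'$. Then $S'$ is closed and
\[
S'-cT=(S'-T')+(T'-cT)
\]
is positive. It is strongly positive if $T$ is. We can take $S=S'/c$.
\end{proof}

\begin{remark}
If $T$ is strongly positive, then \eqref{point} holds with $c_n=\binom np$, as one
checks for decomposable $T$. On $\P^n$ we can regularize by convolution over the
unitary group, which preserves the mass. For strongly positive currents on $\P^n$,
Theorem~\ref{dom} thus holds with $C=\binom np$.
\end{remark}

\section{Generic Lelong numbers}\label{gensec}

Let $u_\epsilon$ and $W_\epsilon$ again be associated with the diagonal in
$X\times X$, and let $\epsilon=e^{-\lambda}$, $\lambda\ge1$. For a positive
pluriharmonic current $T$ of bidimension $(p,p)$ we define
\[
\nu_\lambda(x)=-\frac1\lambda\int_{\{x\}\times X}u_\epsilon\,T\w W_\epsilon^p,
\qquad x\in X.
\]

\begin{lma}\label{conv}
We have $0\le\nu_\lambda\le A^p\|T\|$, and $\nu_\lambda(x)\to\ell_x(T)$ for every $x$
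when $\lambda\to\infty$.
\end{lma}

\begin{proof}
Fix $x$ and let $\mu_\epsilon$ be the measure $T\w W_\epsilon^p$ on $\{x\}\times X$.
It has mass $A^p\|T\|$ by \eqref{coh}, so the bounds follow from \eqref{range}.

The quadratic part of $\rho(x,\cdot)$ at $x$ is a positive definite Hermitian form.
Choose coordinates $z$ centered at $x$ such that $\rho(x,\cdot)=|z|^2+O(|z|^3)$. Near
$x$ we then have, uniformly in $\epsilon$,
\[
W_\epsilon=dd^c\log(|z|^2+\epsilon)+O(|z|^{-1}),\qquad
dd^c\log(|z|^2+\epsilon)=O(|z|^{-2}).
\]
Hence $W_\epsilon^p-(dd^c\log(|z|^2+\epsilon))^p=O(|z|^{1-2p})$. The mass of $T$ in
$B_r$ is $O(r^{2p})$, so \eqref{jensen} gives
\begin{equation}\label{ball}
\mu_\epsilon(B_r)=\Big(\frac{r^2}{r^2+\epsilon}\Big)^p\ell(r)+O(r)
\end{equation}
for almost all small $r$. Now
\[
\nu_\lambda(x)=\int_0^1\mu_\epsilon\{\rho+\epsilon<e^{-s\lambda}\}\,ds.
\]
For fixed $0<s<1$ and large $\lambda$, the set in the integrand lies between two
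balls with radii comparable to $e^{-s\lambda/2}$. These radii tend to $0$ and are
much larger than $\sqrt\epsilon$. By \eqref{ball} the integrand tends to $\ell_x(T)$,
and we conclude by dominated convergence.
\end{proof}

\begin{prop}\label{generic}
Let $Z\subset X$ be an irreducible subvariety of any dimension. There is a number
$\ell_Z(T)$ such that $\ell_x(T)=\ell_Z(T)$ for almost every $x\in Z$ and
$\ell_x(T)\ge\ell_Z(T)$ for every $x\in Z$.
\end{prop}

\begin{proof}
We may assume that $m=\dim Z\ge1$. By Hironaka's theorem there is a modification
$\iota\colon Y\to Z$, where $(Y,\omega_Y)$ is a connected compact K\"ahler manifold.
Pull back $u_\epsilon$ and $W_\epsilon$ to $Y\times X$ by $\iota\times{\rm id}$, and
consider there
\[
R_\epsilon=T\w W_\epsilon^p\w\omega_Y^{m-1}.
\]
This is a positive pluriharmonic current of bidimension $(1,1)$. Its mass does not
depend on $\epsilon$, since the class of $W_\epsilon$ does not. If $\xi$ is a smooth
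function on $Y$, then $dd^c\xi\w\omega_Y^{m-1}$ has top degree on $Y$, and so
\[
\int_Y(\nu_\lambda\circ\iota)\,dd^c\xi\w\omega_Y^{m-1}
=-\frac1\lambda\int_{Y\times X}u_\epsilon\,R_\epsilon\w dd^c\xi.
\]
By Lemma~\ref{sqrt} the right hand side is $O(\lambda^{-1/2})$. In view of
Lemma~\ref{conv} we obtain
\[
\int_Y\ell_{\iota(y)}(T)\,dd^c\xi\w\omega_Y^{m-1}=0
\]
for all $\xi$. Thus the bounded function $y\mapsto\ell_{\iota(y)}(T)$ is harmonic as
a distribution, and hence constant almost everywhere. The inequality at the remaining
points follows by upper semicontinuity.
\end{proof}

\section{Proof of the generalized Siu theorem (Theorem~\ref{siu})}\label{siusec}

Let $S\ge T$ be a closed current as in Theorem~\ref{dom}. The current $S-T$ is then
positive and pluriharmonic, so Proposition~\ref{generic} applies to each of $T$,
$S-T$ and $S$. For every irreducible subvariety $Z$ we get
$\ell_Z(S)=\ell_Z(T)+\ell_Z(S-T)$ and $\ell_x(S-T)\ge\ell_Z(S-T)$ on $Z$. Hence
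\begin{equation}\label{jump}
0\le\ell_x(T)-\ell_Z(T)\le\ell_x(S)-\ell_Z(S),\qquad x\in Z.
\end{equation}

Fix $c>0$. We prove by induction on $\dim Z$ that $E_c(T)\cap Z$ is analytic for each
irreducible $Z$. This is clear if $Z$ is a point. If $c\le\ell_Z(T)$, then
$E_c(T)\cap Z=Z$. Otherwise, by \eqref{jump}, $E_c(T)\cap Z$ is contained in
\[
Z'=\{x\in Z;\ \ell_x(S)\ge\ell_Z(S)+c-\ell_Z(T)\}.
\]
This set is analytic by Siu's theorem, and it is a proper subset of $Z$ since
$\ell_x(S)=\ell_Z(S)$ almost everywhere. The induction hypothesis applies to each of
its finitely many irreducible components. Taking $Z=X$ we find that $E_c(T)$ is
analytic. It has dimension at most $p$ since it is contained in $E_c(S)$.

Next we claim that if $Z$ is irreducible of dimension $p$, then
\begin{equation}\label{top}
\1_ZT=\ell_Z(T)[Z].
\end{equation}
We have $0\le\1_ZT\le\1_ZS=\ell_Z(S)[Z]$. If $g$ is a local holomorphic function that
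vanishes on $Z$, it follows that $\1_ZT\w i\,dg\w d\bar g=0$. By the Cauchy-Schwarz
inequality, $\1_ZT$ is then annihilated by $dg$ and by $d\bar g$. Hence
$\1_ZT=h[Z]$ for a bounded measurable function $h\ge0$ on $Z_{\rm reg}$. Moreover,
$T-\1_ZT\le S-\ell_Z(S)[Z]$, and the latter current has Lelong number zero almost
everywhere on $Z$. By Lebesgue's differentiation theorem, $\ell_x(T)=h(x)$ almost
everywhere on $Z$. Thus \eqref{top} follows from Proposition~\ref{generic}.

Let $Z_j$ be the $p$-dimensional irreducible components of the sets $E_{1/m}(T)$,
$m=1,2,\ldots$, and let $\beta_j=\ell_{Z_j}(T)$. Since $T\le S$, the current $T$ has
no mass on analytic sets of dimension less than $p$. By \eqref{top}, the restriction
of $T$ to $\bigcup Z_j$ is therefore the closed current $\sum\beta_j[Z_j]$. The
remainder $N$ is positive and pluriharmonic, and it has no mass on any subvariety of
dimension $p$. Applying \eqref{top} to $N$ we get $\ell_Z(N)=0$ for each irreducible
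$Z$ of dimension $p$. Thus the analytic sets $E_c(N)$ have dimension less than $p$.
This proves Theorem~\ref{siu}. \qed

\begin{proof}[Proof of Corollary~\ref{alg}]
In (i), the current $N$ in \eqref{dec} is carried by $\bigcup_mE_{1/m}(T)$. Since it
has no mass on analytic sets of dimension at most $p$, it vanishes. In (ii), $S$ has
mass on $V$, so $\1_VS=\beta[V]$ with $\beta>0$. Hence $V\subset E_\beta(S)$.
\end{proof}

\section{King's formula and intersections}\label{kingsec}

Let $\J$ be a coherent ideal sheaf on $X$ with zero set $Z$, and let $W_\epsilon$ be
as in Section~\ref{bm}. The forms $W_\epsilon$ converge locally uniformly on
$X\setminus Z$ to a form $W_0$.

\begin{thm}[King's formula]\label{king}
Let $T$ be positive and pluriharmonic of bidimension $(p,p)$, and let $0\le k\le p$.
The currents $T\w W_\epsilon^k$ have constant mass. If $R$ is any weak limit as
$\epsilon\to0$, then
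\[
M_k=\1_ZR\qquad\text{and}\qquad P_k=\1_{X\setminus Z}R
\]
are positive and pluriharmonic. The current $P_k$ and the cohomology class of $M_k$
do not depend on the choice of limit. The sets $E_c(M_k)$ and $E_c(P_k)$ are analytic,
and
\begin{equation}\label{kingf}
M_k=\sum_j\beta_j^k[Z_j^k]+N_k,
\end{equation}
where the $Z_j^k\subset Z$ are irreducible of dimension $p-k$, the $\beta_j^k$ are
positive constants, and $N_k$ is positive and pluriharmonic with $\dim E_c(N_k)<p-k$.
\end{thm}

\begin{proof}
The currents $T\w W_\epsilon^k$, and hence $R$, are positive and pluriharmonic and
lie in the class of $T\w(A\omega)^k$. Clearly $P_k$ is the extension by zero of
$T\w W_0^k$. With $\epsilon=e^{-\lambda}$, the functions $-u_\epsilon/\lambda$ tend
boundedly to $\1_Z$. If $k<p$, Lemma~\ref{sqrt} applied to $R$ therefore shows that
$dd^cM_k=0$, cf.\ the cut-off theorem in \cite{B}. If $k=p$ this is trivial. Thus
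$P_k$ is pluriharmonic as well, and the class of $M_k=R-P_k$ is independent of the
limit. The remaining statements follow from Theorem~\ref{siu}.
\end{proof}

Assume that $T$ is the current of integration over a subvariety and that
$\rho=|f|^2$ locally, for a tuple $f$ of generators of $\J$. Up to terms that contain
$\omega$ as a factor, $M_k$ is then the Bochner-Martinelli current of \cite{ASWY},
and \eqref{kingf} is the formula proved there. In that case the Lelong numbers of
$M_k$ and $P_k$ are the Segre numbers and the polar multiplicities of $\J$. For
general $T$ we do not claim that $M_k$ itself is independent of the limit.

To intersect $T_1,\ldots,T_r$ one considers their tensor product along the diagonal
in $X^r$. The tensor product is in general not pluriharmonic, so \eqref{coh} gives no
control of the mass. The domination theorem does.

\begin{prop}\label{prod}
Let $T_1,\ldots,T_r$ be strongly positive pluriharmonic currents on $X$, and let
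$W_\epsilon$ be associated with a coherent ideal sheaf on $X^r$, for instance that of
the diagonal. Then
\[
\big\|(T_1\otimes\cdots\otimes T_r)\w W_\epsilon^k\big\|\le C\,\|T_1\|\cdots\|T_r\|,
\]
where $C$ is independent of $\epsilon$ and of the currents. Each weak limit, as
$\epsilon\to0$, is dominated by a closed positive current that satisfies the same
bound.
\end{prop}

\begin{proof}
Choose closed currents $S_i$ as in Theorem~\ref{dom}, with $S_i-T_i$ strongly
positive. Then $T_1\otimes\cdots\otimes T_r\le S_1\otimes\cdots\otimes S_r$. The
currents $(S_1\otimes\cdots\otimes S_r)\w W_\epsilon^k$ are closed and positive.
Their mass is independent of $\epsilon$ and at most a constant times
$\|S_1\|\cdots\|S_r\|$. Now pass to a subsequence.
\end{proof}

\section{Examples}\label{exsec}

We first note that Theorem~\ref{dom} fails on general compact complex manifolds.

\begin{ex}
On the Hopf surface $(\C^2\setminus\{0\})/(z\sim2z)$ the positive form
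$T=|z|^{-2}dd^c|z|^2$ is pluriharmonic. The form $\theta=dd^c\log|z|^2$ is
nonnegative, nonzero and $d$-exact there. A closed current $S\ge T$ would give
$0=\int S\w\theta\ge\int T\w\theta>0$.
\end{ex}

Our second example lives on the graph of a Borel series, weighted by a harmonic
measure. Similar graphs occur in the study of pluripolar hulls, see \cite{EW}.

\begin{proof}[Proof of Theorem~\ref{local}]
Let $a_1,a_2,\ldots$ be distinct points that are dense in the unit disc. Put
$r_j=4^{-j}$, and let $K$ be the closed unit disc with the open discs $D(a_j,r_j)$
removed. Then $K$ has positive area. Let $b_m$ be the minimum of $1$ and the numbers
$|a_i-a_j|$, $i<j\le m$. Choose $\epsilon_j>0$ so small that, with
$\delta_j=2^j\epsilon_j$ and $c_j=1/\log(3/\delta_j)$,
\begin{equation}\label{choice}
\epsilon_j\le2^{-j}r_j^2,\qquad\sum_jc_j\log\frac3{r_j}\le\frac12,\qquad
\eta_m:=\sum_{j>m}\frac{\epsilon_j}{r_j}\le\Big(\frac{b_m}4\Big)^{m^2}.
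\end{equation}
Let
\[
g_m(x)=\sum_{j\le m}\frac{\epsilon_j}{x-a_j}.
\]
Outside the discs $D(a_j,\delta_j)$, and in particular on $K$, we have $|g_m|<1$. On
$K$ the $g_m$ converge uniformly to a function $g$ with Lipschitz constant at most
$1$, and $|g-g_m|\le\eta_m$.

Choose a regular value $R_m\in(2,3)$ of $|g_m|$ and let
$U_m=\{|x|<2,\ |g_m(x)|<R_m\}$. Let $h_m$ be the harmonic function in $U_m$ that is
$1$ on $\{|x|=2\}$ and $0$ on $\{|g_m|=R_m\}$. The function
\[
H_m(x)=1+\sum_{j\le m}c_j\log\frac{|x-a_j|}3
\]
is harmonic in $U_m$ and at most $1$. It is nonpositive on $\{|g_m|=R_m\}$, since this
set is covered by the discs $D(a_j,\delta_j)$, $j\le m$. By the maximum principle and
\eqref{choice},
\begin{equation}\label{half}
h_m\ge H_m\ge1/2\quad\text{on }K.
\end{equation}

Let $T_m$ be the current of integration over the graph of $g_m$, weighted by $h_m$,
in the bidisc $\Omega=\{|x|<2,\ |y|<2\}$. It is positive and pluriharmonic in
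$\Omega$. To bound its mass, take a smooth function $\chi\ge0$ with compact support
in $\{|x|<2\}$ that is $1$ for $|x|\le3/2$. Put $v=R_m^2-|g_m|^2$. Both $h_m$ and $v$
vanish on $\{|g_m|=R_m\}$, so Green's formula gives
$\int_{U_m}h_m\,dd^c(\chi v)=0$. On $\{3/2\le|x|\le2\}$ the functions $g_m$ and $g_m'$
are uniformly bounded, and $0\le h_m\le1$. It follows that
$\int_{U_m}h_m\,dd^c|g_m|^2$ is bounded independently of $m$. Thus a subsequence of
$T_m$ converges to a positive pluriharmonic current $T$ in $\Omega$.

Let $\gamma(x)=(x,g(x))$. By \eqref{half},
\[
T\w dd^c|x|^2\ge\tfrac12\,\gamma_*\big(\1_K\,dd^c|x|^2\big).
\]
The closed ball of radius $\sqrt2\,r$ about $\gamma(x)$ contains
$\gamma(K\cap D(x,r))$. Hence $\ell_{\gamma(x)}(T)\ge1/4$ at every density point $x$
of $K$.

Suppose that $E_{1/4}(T)$ is contained in a countable union of local analytic curves.
Each such curve is a countable union of points, subsets of vertical lines, and graphs
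of holomorphic functions. We can therefore find a disc $\Delta$ in the unit disc, a
function $\varphi$ holomorphic near $\overline\Delta$, and a compact set
$L\subset K\cap\Delta$ of positive area, such that $g=\varphi$ on $L$. Fix $i$ with
$a_i\in\Delta$. For $m\ge i$ the function
\[
F_m=(g_m-\varphi)\prod_{j\le m}(x-a_j)
\]
is holomorphic in $\Delta$. It is bounded by $C2^m$ in $\Delta$ and by $2^m\eta_m$ on
$L$, where $C\ge1$ is independent of $m$. By the two constants theorem there is a
$\tau>0$, independent of $m$, such that
\[
\epsilon_i\,b_m^m\le|F_m(a_i)|\le C2^m\eta_m^\tau.
\]
If $\tau m\ge1$, then \eqref{choice} gives $\epsilon_i\le C2^{-m}$, which is impossible
for large $m$.

Finally, if a closed positive current $S$ dominated $T$, then $E_{1/4}(T)$ would be
contained in the analytic set $E_{1/4}(S)$, which has dimension at most $1$.
\end{proof}

\end{document}
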